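\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Base points of adjoint bundles]{Base points of adjoint bundles
are not detected by curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}{Claim}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

\begin{abstract}
We show that Reider's theorem has no analogue in dimension $n\geq 3$
that involves only the volume and the degrees of curves, however large
these are required to be. In fact, a single subvariety of any prescribed
dimension can force an adjoint bundle to have a base point, while all
the other subvarieties have arbitrarily large degree. It follows that each
term in the freeness criterion of Angehrn, Siu, and Koll\'ar is necessary
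and has the optimal constant. The examples are built from unitary flat
bundles on curves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our main result says that a numerical criterion for the freeness of
adjoint bundles cannot ignore the subvarieties of any dimension.
All varieties are complex. Subvarieties are closed, irreducible, and of
positive dimension, and we write $\deg_LZ=L^{\dim Z}\cdot Z$.

\begin{thm}[Main theorem]\label{main}
Let $n$, $d$, $r$, and $N$ be positive integers with $d\leq n$.
Then there are a smooth projective variety $X$ of dimension $n$, an ample
Cartier divisor $L$ on $X$, a smooth subvariety $Y\subset X$ of dimension
$d$, and a subscheme $\Xi\subset Y$ of length $r$ with the following
properties.
\begin{itemize}
\item[(i)] $\deg_LY=r$.
\item[(ii)] $\deg_LZ\geq N$ for every subvariety $Z\subset X$ other than $Y$.
\item[(iii)] The restriction map
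$$
H^0(X,\mathcal O_X(K_X+dL))\to H^0(\Xi,\mathcal O_\Xi(K_X+dL))
$$
is not surjective.
\end{itemize}
We may take $\Xi$ to be reduced, or to be supported at one point.
\end{thm}

For $r=1$, property (iii) means that $|K_X+dL|$ has a base point.
Taking $d=n-1$ and $M=(n-1)L$, we obtain the statement in the title.

\begin{thm}[Failure of the curve criterion]\label{reider}
For every $n\geq 3$ and every $N$, there are a smooth projective variety
$X$ of dimension $n$ and an ample Cartier divisor $M$ on $X$ such that
$M^n\geq N$ and $M\cdot C\geq N$ for every curve $C\subset X$, but
$|K_X+M|$ has a base point.
\end{thm}

The case $d=n$ concerns the extremal case of Fujita's freeness conjecture.
The familiar varieties on which $|K_X+nL|$ is not free contain a curve of
degree one. In general, no subvariety of small degree need be present.

\begin{thm}[Extremal varieties without lines]\label{extremal}
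For every $n\geq 2$ and every $N$, there are a smooth projective variety
$X$ of dimension $n$ and an ample Cartier divisor $L$ on $X$ such that
$L^n=1$, the linear system $|K_X+nL|$ has a base point, and
$\deg_LZ\geq N$ for every subvariety $Z\subsetneq X$.
\end{thm}

Together with Koll\'ar's form of the Angehrn--Siu theorem, Theorem
\ref{main} gives the exact bound that is needed in each dimension.

\begin{thm}[Optimal constants]\label{optimal}
Let $n$, $d$, and $c$ be positive integers with $d\leq n$.
Then the following conditions are equivalent.
\begin{itemize}
\item[(a)] There is an integer $N$ with this property. Let $M$ be an
ample Cartier divisor on a smooth projective variety $X$ of dimension $n$.
If $\deg_MZ\geq c$ for all subvarieties of dimension $d$, and
$\deg_MZ\geq N$ for all the other subvarieties, then $|K_X+M|$ is free.
\item[(b)] $c>d^d$.
\end{itemize}
The equivalence remains true if we replace ``is free'' with ``separates
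any two distinct points'' and $d^d$ with $2d^d$.
\end{thm}

Let us describe the background. Let $M$ be an ample Cartier divisor on a
smooth projective variety $X$ of dimension $n$. If $M\cdot C\geq 2n$ for
every curve $C$, then $K_X+M$ is nef by the cone theorem, and
$|m(K_X+M)|$ is free for $m\gg0$ by the non-vanishing and base point free
theorems. See \cite{fujino} for these theorems in the generality of log
canonical pairs. Thus curves control all large multiples of $K_X+M$.
It is natural to ask whether they control $K_X+M$ itself when $M^n$ is
large. On surfaces they do: by Reider's theorem \cite{reider}, the
inequalities $M^2\geq5$ and $M\cdot C\geq2$ imply that $|K_X+M|$ is free.
The higher-dimensional criteria of Ein and Lazarsfeld \cite{el}, Angehrn
and Siu \cite{as}, Koll\'ar \cite{kollar}, and Fujino \cite{fujino2} impose
conditions on subvarieties of every dimension. Our theorems show that this
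is not a defect of the method of log canonical centers.

Small constants are easy to rule out. For example, a very general abelian
surface with a polarization of type $(1,2)$ has base points and no curves
of degree less than four, and one may take its product with a curve.
However, such surfaces form a bounded family. The difficulty is to keep the
degree of $Y$ fixed while the degrees of all its proper subvarieties tend
to infinity.

Fujita's freeness conjecture, which asserts that $|K_X+(n+1)L|$ is free,
was recently proved in \cite{openai}; see also the linear bound in
\cite{han}. We do not use these results. Our examples do not decide
Fujita's very ampleness conjecture. They also have infinite fundamental
group, and we do not know whether Theorem \ref{reider} holds with $X$
simply connected.

The construction starts from Mumford's ruled surface
\cite[Chapter I, \S10]{hartshorne} and its generalization to higher rank by
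Subramanian \cite{subramanian}. There, a nef divisor of volume zero has
positive degree on all proper subvarieties. We need these degrees to be
uniformly large on horizontal subvarieties, which do not form a bounded
family. We obtain this from a ramified base change and the classical
description of degrees by Chow forms (cf.~\cite{bost}). The choice of a
family of hypersurfaces with no small curves in any fiber is modeled on
Miranda's examples (cf.~\cite[Section 5.2]{lazarsfeld}).

The paper is arranged as follows. Section \ref{sec2} recalls the known
results that we use. In Section \ref{sec3}, we prove a gap theorem for the
degrees of subvarieties of a flat projective bundle. Section \ref{sec4}
constructs the variety $Y$. These two sections are the core of the paper.
In Section \ref{sec5}, we embed $Y$ in a variety of dimension $n$ and
prove Theorems \ref{main}, \ref{reider}, and \ref{extremal}.
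Theorem \ref{optimal} is proved in Section \ref{sec6}.

\begin{notation}
For a vector bundle $\mathcal V$, we put
$\mathbb P(\mathcal V)=\operatorname{Proj}\Sym\mathcal V$.
We often use the same letter for a divisor and for its pull-back or
restriction. A subvariety of a variety over a curve $B$ is
{\em horizontal} if it dominates $B$, and {\em vertical} otherwise.
A {\em unitary flat bundle} on $B$ is the holomorphic vector bundle
associated to a unitary representation of $\pi_1(B)$. Duals, tensor
products, symmetric and exterior powers, and pull-backs of unitary flat
bundles are unitary flat. A complete linear system {\em separates} two
distinct points if the restriction map to these points is surjective.
\end{notation}

\section{On flat bundles and freeness criteria}\label{sec2}

Nothing in this section is new. We need only the easy direction of the
theorem of Narasimhan and Seshadri.

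\begin{thm}[{\cite{ns}}]\label{ns}
On a smooth projective curve of genus at least two, the bundle associated
to an irreducible unitary representation of the fundamental group is
stable of degree zero.
\end{thm}

\begin{lem}\label{flat}
Let $\mathcal W$ be a unitary flat bundle on a smooth projective curve
$B$ of genus $g\geq2$.
\begin{itemize}
\item[(1)] Every invertible subsheaf of $\mathcal W$ has degree $\leq0$.
\item[(2)] If the representation has no invariant line, then every
invertible subsheaf of $\mathcal W$ has degree $\leq-1$.
\item[(3)] If $G$ is a divisor of degree $\geq2g$, then $\mathcal W(G)$
is generated by global sections.
\end{itemize}
\end{lem}

\begin{proof}
A unitary representation is a direct sum of irreducible ones, so (1) and
(2) follow from Theorem \ref{ns}. For $t\in B$, the group
$H^1(B,\mathcal W(G-t))$ is dual to
$\operatorname{Hom}(\mathcal O_B(G-t-K_B),\mathcal W^*)$. The latter
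vanishes by (1), and this gives (3).
\end{proof}

\begin{lem}\label{dense}
Let $d\geq2$. There are a smooth projective curve $B_0$ of genus at least
two and a homomorphism $\rho:\pi_1(B_0)\to\SU(d)$ with dense image.
For $m\geq1$ and $1\leq k\leq d-1$, the representation of $\pi_1(B_0)$ on
$(\Sym^m(\mathbb C^d)^*)^{\otimes k}$ has no invariant line.
\end{lem}

\begin{proof}
Choose $g\geq2$ maximal tori of $\SU(d)$ whose Lie algebras span
$\mathfrak{su}(d)$, and a topological generator of each torus. These $g$
elements generate a dense subgroup. The fundamental group of a curve of
genus $g$ surjects onto the free group of rank $g$, so $\rho$ exists.

An invariant line is invariant under $\SU(d)$, hence under
$\SL(d,\mathbb C)$. This group has no non-trivial characters. Thus the
line is spanned by an $\SL(d,\mathbb C)$-invariant polynomial on
$(\mathbb C^d)^k$ which is homogeneous of degree $mk>0$. Since $k<d$, the
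group acts transitively on linearly independent $k$-tuples. So the
polynomial is constant, a contradiction.
\end{proof}

The next theorem is used only for the implication (b) $\Rightarrow$ (a)
in Theorem \ref{optimal}. We state it for smooth varieties.

\begin{thm}[{\cite[Theorems 5.8 and 5.9]{kollar}, cf.~\cite{as}}]\label{ask}
Let $M$ be an ample Cartier divisor on a smooth projective variety $X$ of
dimension $n$, and let $r\in\{1,2\}$. Let $c_1,\dots,c_n$ be positive real
numbers such that $\deg_MZ>c_k^k$ for every $k$ and every subvariety $Z$
of dimension $k$, and such that
$$
\sum_{k=1}^n\frac{r^{1/k}\,k}{c_k}\leq1.
$$
Then $|K_X+M|$ is free if $r=1$, and it separates any two distinct points
if $r=2$.
\end{thm}

\section{Gap theorem}\label{sec3}

We fix integers $d\geq2$ and $N\geq2$. Let $B_0$ and $\rho$ be as in
Lemma \ref{dense}, and let $\mathcal V_0$ be the bundle associated to
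$\rho$. Choose a prime $p\geq N$ and a cyclic cover
$$
\varphi:B\to B_0
$$
of degree $p$ which is totally ramified at $e\geq2N$ points. Such a cover
is defined by a reduced member of $|pG_0|$, where $G_0$ is a divisor of
large degree. We put
$$
\mathcal V=\varphi^*\mathcal V_0,\qquad P=\mathbb P(\mathcal V),
$$
and denote the tautological class of $P$ by $\zeta$. Then $\mathcal V$ is
unitary flat of rank $d$, we have $\det\mathcal V\simeq\mathcal O_B$, and
$\dim P=d$.

\begin{thm}[Gap theorem]\label{gap}
Every horizontal subvariety $Z\subsetneq P$ satisfies
$\zeta^{\dim Z}\cdot Z\geq N$. In particular, $\zeta$ is nef.
\end{thm}

The cover $\varphi$ enters through the following lemma. What matters is
that the bound does not depend on the rank.

\begin{lem}\label{sub}
Let $\mathcal W_0$ be a unitary flat bundle on $B_0$ whose representation
has no invariant line. Then every invertible subsheaf $\mathcal A$ of
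$\mathcal W=\varphi^*\mathcal W_0$ has degree $\leq-N$.
\end{lem}

\begin{proof}
After saturating, we may assume that $\mathcal A$ is a subbundle. It
corresponds to a morphism $\alpha$ over $B_0$ from $B$ to the bundle of
lines in $\mathcal W_0$. Let $\sigma$ generate the Galois group of
$\varphi$. Then $\alpha\circ\sigma$ corresponds to a line subbundle
$\mathcal A'\subset\mathcal W$ with $\mathcal A'\simeq\sigma^*\mathcal A$.

Suppose that $\alpha\circ\sigma=\alpha$. Then $\alpha$ factors through
$B_0$, so $\mathcal A=\varphi^*\mathcal A_0$ for a line subbundle
$\mathcal A_0\subset\mathcal W_0$. Lemma \ref{flat} (2) gives
$\deg\mathcal A=p\deg\mathcal A_0\leq-p\leq-N$.

Suppose that $\alpha\circ\sigma\neq\alpha$. Then the natural map
$$
\mathcal A\otimes\mathcal A'\to\textstyle\bigwedge^2\mathcal W
$$
is not zero. It vanishes at the $e$ fixed points of $\sigma$, because
$\alpha$ and $\alpha\circ\sigma$ agree there. By Lemma \ref{flat} (1), we
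have $2\deg\mathcal A+e\leq0$. Hence $\deg\mathcal A\leq-N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We put $k=\dim Z$, so that $1\leq k\leq d-1$. Let $h:Z\to B$ be the
projection. In the Chow group of $B$, we have
$$
h_*(\zeta^j\cap[Z])=
\begin{cases}
0&\text{if }j<k-1,\\
m[B]&\text{if }j=k-1,\\
[F]&\text{if }j=k.
\end{cases}
$$
Here $m\geq1$ is the degree of a fiber of $h$ in $\mathbb P^{d-1}$, and
$F$ is a divisor on $B$ of degree $\zeta^k\cdot Z$.

Let $Q$ be the fiber product over $B$ of $k$ copies of
$\mathbb P(\mathcal V^*)$, with tautological classes
$\eta_1,\dots,\eta_k$. The identity of $\mathcal V$ defines a section of
$\mathcal O(\zeta+\eta_i)$ on $Z\times_BQ$ for each $i$. It cuts out a
hyperplane in the $i$-th factor over each point of $Z$. Therefore the
common zero scheme $I$ of these sections is a
$(\mathbb P^{d-2})^k$-bundle over $Z$, and
$$
[I]=\prod_{i=1}^k(\zeta+\eta_i)\cap[Z\times_BQ].
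$$
Note that $\dim I=k(d-1)=\dim Q-1$. We push this equality forward to $Q$.
By the projection formula and flat base change
\cite[Proposition 1.7]{fulton}, the push-forward of $[I]$ is an effective
divisor linearly equivalent to $m(\eta_1+\dots+\eta_k)+F$. Thus
$$
H^0\bigl(B,(\Sym^m\mathcal V^*)^{\otimes k}\otimes\mathcal O_B(F)\bigr)\neq0.
$$
In other words, $\mathcal O_B(-F)$ is a subsheaf of
$\varphi^*(\Sym^m\mathcal V_0^*)^{\otimes k}$. Lemmas \ref{dense} and
\ref{sub} give $\zeta^k\cdot Z=\deg F\geq N$.

The case $k=1$ shows that $\zeta$ is positive on horizontal curves. It is
also positive on vertical curves, so it is nef.
\end{proof}

\section{Hypersurfaces without small subvarieties}\label{sec4}

We now prove the case $n=d$ of the main theorem, with some additional
information.

\begin{thm}\label{hyper}
Let $d$, $r$, and $N$ be positive integers. There are a smooth projective
variety $Y$ of dimension $d$, a surjective morphism from $Y$ to a smooth
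projective curve $B$ of genus at least two, an ample Cartier divisor $H$
on $Y$, and a subscheme $\Xi\subset Y$ of length $r$ such that
\begin{itemize}
\item[(i)] $H^d=r$,
\item[(ii)] $\deg_HZ\geq N$ for every subvariety $Z\subsetneq Y$,
\item[(iii)] $H^0(Y,\mathcal O_Y(K_Y+dH))\to
H^0(\Xi,\mathcal O_\Xi(K_Y+dH))$ is not surjective, and
\item[(iv)] $K_Y$ is ample.
\end{itemize}
We may take $\Xi$ to be reduced, or to be supported at one point.
\end{thm}

\begin{proof}
For any non-zero effective divisor $D$ on a smooth projective curve $B$,
the residue theorem shows that
\begin{equation}\label{residue}
H^0(B,\mathcal O_B(K_B+D))\to H^0(D,\mathcal O_D(K_B+D))
\end{equation}
is not surjective. This settles the case $d=1$, with $Y=B$ of genus two
and $H=\Xi=D$ of degree $r$.

Assume that $d\geq2$. We may also assume that $N\geq2$. Let $B$,
$\mathcal V$, $P$, and $\zeta$ be as in Section \ref{sec3}. Fix any
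effective divisor $D$ of degree $r$ on $B$, and a divisor $G$ on $B$ with
$\deg G\geq2g(B)$. We put
$$
f:W=\mathbb P(\mathcal V\oplus\mathcal O_B(-G))\to B
$$
and let $H$ be a tautological divisor on $W$. Let $\Sigma\subset W$ be the
section given by the quotient $\mathcal O_B(-G)$. We identify $\Sigma$ with
$B$. Then
\begin{equation}\label{basic}
\begin{gathered}
H|_\Sigma\sim-G,\qquad H^{d+1}=-\deg G,\\
K_W\sim-(d+1)H+f^*(K_B-G).
\end{gathered}
\end{equation}
Note that $H$ is not nef on $W$.

The irreducible curves of degree $<N$ in $\mathbb P^d$ are parametrized by
a scheme of finite type. Let $\gamma$ be its dimension, and choose an
integer $\delta\geq\max\{\gamma+2,d+2\}$. We consider the divisor
$$
\Theta=\delta H+f^*(\delta G+D).
$$
We have
$$
f_*\mathcal O_W(\Theta)=\mathcal O_B(D)\oplus
\bigoplus_{j=1}^\delta(\Sym^j\mathcal V)(jG+D),
$$
and restriction to $\Sigma$ is the projection to the first summand.
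Let $s_0$ be a section of the first summand with divisor $D$. Let
$\Lambda$ be the space of global sections of the sum of the other
summands. These summands are generated by global sections by Lemma
\ref{flat} (3). Therefore we have the following property.
\begin{itemize}
\item[($*$)] For every $t\in B$, the space $\Lambda$ surjects onto the
space of forms of degree $\delta$ on $W_t\simeq\mathbb P^d$ that vanish at
the point $\Sigma\cap W_t$.
\end{itemize}
We define $Y\subset W$ by the equation $s_0+a=0$, where $a\in\Lambda$ is
general. We put $\Xi=Y\cap\Sigma$. As a subscheme of $\Sigma$, it is
equal to $D$.

\begin{cla}\label{c1}
Every vertical subvariety $Z\subset Y$ satisfies $\deg_HZ\geq N$.
\end{cla}

\begin{proof}[Proof of Claim \ref{c1}]
Let $C\subset W_t$ be an irreducible curve. There are two linear forms
whose ratio is a non-constant function on $C$. Their monomials of degree
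$\delta$ are linearly independent on $C$. So the forms of degree $\delta$
span a subspace of $H^0(C,\mathcal O_C(\delta))$ of dimension at least
$\delta+1$. By ($*$), the image of $\Lambda$ has dimension at least
$\delta$. Hence the set of $a\in\Lambda$ for which $s_0+a$ vanishes on $C$
is empty or an affine subspace of codimension at least $\delta$.

The pairs $(t,C)$ with $\deg C<N$ form a family of dimension at most
$\gamma+1<\delta$. Thus, for general $a$, no fiber of $Y\to B$ contains a
curve of degree $<N$. A vertical subvariety of degree $<N$ would contain
such a curve, as we see by cutting it with general hyperplanes.
\end{proof}

In particular, $Y$ contains no line of any $W_t$, and every fiber of
$Y\to B$ is a hypersurface in $\mathbb P^d$.

\begin{cla}\label{c2}
$Y$ is smooth and irreducible.
\end{cla}

\begin{proof}[Proof of Claim \ref{c2}]
By ($*$), the linear system $\mathbb Cs_0\oplus\Lambda$ has no base points
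outside $\Sigma$. So $Y\setminus\Sigma$ is smooth by Bertini's theorem.
Let $t$ be one of the finitely many points in the support of $D$.
Then $s_0$ vanishes on $W_t$. By ($*$), the form $a|_{W_t}$ has a non-zero
linear term at $\Sigma\cap W_t$. Hence $Y$ is smooth at this point too.
The fibers of $Y\to B$ are connected because $d\geq2$. Thus $Y$ is
connected.
\end{proof}

\begin{cla}\label{c3}
Every horizontal subvariety $Z\subsetneq Y$ satisfies $\deg_HZ\geq N$.
\end{cla}

\begin{proof}[Proof of Claim \ref{c3}]
Let $\mu:\widetilde W\to W$ be the blow-up along $\Sigma$, with
exceptional divisor $E$. The projection from $\Sigma$ defines a
$\mathbb P^1$-bundle $\pi:\widetilde W\to P$ such that
$$
\mu^*H\sim\pi^*\zeta+E.
$$
The morphism $\mu$ maps each fiber of $\pi$ onto a line in some $W_t$.
Since $Y\cap\Sigma$ is finite, $Z$ has a strict transform $\widetilde Z$.
Since $Y$ contains no such line, $\pi$ is finite on $\widetilde Z$.
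So $\pi(\widetilde Z)$ is a horizontal subvariety of $P$ of dimension
$k=\dim Z<d$. Theorem \ref{gap} gives
$$
(\pi^*\zeta)^k\cdot\widetilde Z\geq\zeta^k\cdot\pi(\widetilde Z)\geq N.
$$
The cycle $E\cdot\widetilde Z$ is effective, and $\mu$ maps its support to
a finite set. Therefore
\begin{align*}
H^k\cdot Z-(\pi^*\zeta)^k\cdot\widetilde Z
&=\sum_{i=0}^{k-1}(\mu^*H)^i\cdot(\pi^*\zeta)^{k-1-i}\cdot E\cdot\widetilde Z\\
&=(\pi^*\zeta)^{k-1}\cdot E\cdot\widetilde Z.
\end{align*}
The last number is non-negative because $\zeta$ is nef.
\end{proof}

Claims \ref{c1} and \ref{c3} give (ii). By \eqref{basic}, we have
$$
H^d\cdot Y=-\delta\deg G+(\delta\deg G+r)=r,
$$
which is (i). By (i), (ii), and the Nakai--Moishezon criterion, $H$ is
ample on $Y$. By adjunction,
$$
K_Y\sim(\delta-d-1)H+f^*(K_B+(\delta-1)G+D).
$$
This is the sum of an ample divisor and a nef divisor, so (iv) holds.

It remains to prove (iii). We put $R=K_W+Y+dH$, so that
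$R|_Y\sim K_Y+dH$. The divisor $R-Y$ has degree $-1$ on the fibers of $f$.
Hence all its cohomology groups vanish, and
$$
H^0(W,\mathcal O_W(R))\simeq H^0(Y,\mathcal O_Y(K_Y+dH)).
$$
On the other hand, \eqref{basic} gives
$$
R|_\Sigma\sim-(\delta-1)G+K_B+(\delta-1)G+D=K_B+D.
$$
Since $\Xi\subset\Sigma$, the map in (iii) factors through the map
\eqref{residue}. Therefore it is not surjective. Finally, $D$ was an
arbitrary effective divisor of degree $r$, which gives the last assertion.
\end{proof}

\begin{rem}
The map $f^*\mathcal V\to\mathcal O_Y(H)$ is a section of the bundle
$f^*\mathcal V^*\otimes\mathcal O_Y(H)$. Its zero scheme is $\Xi$, and the
determinant of the bundle is $\mathcal O_Y(dH)$. So (iii) is a
Cayley--Bacharach relation in the sense of Griffiths and Harris \cite{gh}.
If $\mathcal V$ were trivial, then $\Xi$ would be the intersection of $d$
members of $|H|$, and the partial intersections would have degree $r$.
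The twist by $\mathcal V$ preserves the relation and removes the partial
intersections. For $d=2$ and $r=1$, this bundle is the one that appears in
Reider's method. It satisfies $c_1^2=4c_2$, so Bogomolov's theorem does not
produce a curve.
\end{rem}

\section{Proof of the main theorem}\label{sec5}

To pass to dimension $n>d$, we embed $Y$ with trivial normal bundle in such
a way that it does not move. We use a well-known ruled surface.

\begin{lem}\label{ruled}
Let $B$ be a smooth projective curve of positive genus. There is a
$\mathbb P^1$-bundle $S\to B$ with a section $\Gamma$ such that
$\mathcal O_\Gamma(\Gamma)\simeq\mathcal O_\Gamma$ and $\Gamma\cdot C>0$
for every irreducible curve $C\neq\Gamma$.
\end{lem}

\begin{proof}
Take a non-split extension
$$
0\to\mathcal O_B\to\mathcal U\to\mathcal O_B\to0
$$
and put $S=\mathbb P(\mathcal U)$. Let $\Gamma$ be the section given by the
quotient. The subsheaf defines a section of $\mathcal O_S(1)$ with divisor
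$\Gamma$. Hence $\mathcal O_\Gamma(\Gamma)$ is trivial. Suppose that a
curve $C$ is disjoint from $\Gamma$. Then $C$ is horizontal, and the
extension splits on the normalization $C^\nu$ of $C$. This is impossible,
since the trace shows that
$H^1(B,\mathcal O_B)\to H^1(C^\nu,\mathcal O_{C^\nu})$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y\to B$, $H$, and $\Xi$ be as in Theorem \ref{hyper}. If $n=d$, then
we take $X=Y$ and $L=H$. Assume that $n>d$.

Let $T$ be the fiber product over $B$ of $n-d$ copies of the surface $S$ in
Lemma \ref{ruled}. Let $\Gamma_1,\dots,\Gamma_{n-d}$ be the pull-backs of
$\Gamma$ to $T$. Their intersection is a section $\Gamma_T$ of $T\to B$.
The divisor $\xi=\sum\Gamma_i$ is nef, and it is ample over $B$. By Lemma
\ref{ruled}, it is trivial on $\Gamma_T$ and positive on every other
irreducible curve of $T$.

We put $X=Y\times_BT$. This is a smooth projective variety of dimension
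$n$. We identify $Y$ with $Y\times_B\Gamma_T\subset X$. The divisor
$H+\varepsilon\xi$ is ample on $X$ for $0<\varepsilon\ll1$, and $\xi$ is
nef. Therefore
$$
A=H+\xi\quad\text{and}\quad L=A+N\xi
$$
are ample. The subvariety $Y$ is the complete intersection of the
pull-backs of the $\Gamma_i$, and each of these divisors is trivial on
$Y$. Hence
$$
L|_Y\sim H\quad\text{and}\quad(K_X+dL)|_Y\sim K_Y+dH.
$$
So (i) and (iii) follow from Theorem \ref{hyper}.

Let us prove (ii). Let $Z\neq Y$ be a subvariety of dimension $k$, and let
$Z_T$ be its image in $T$. Suppose first that $Z_T$ is a point or
$\Gamma_T$. Then the projection $X\to Y$ maps $Z$ isomorphically onto a
proper subvariety of $Y$, and $\xi$ is trivial on $Z$. Thus
$\deg_LZ\geq N$ by Theorem \ref{hyper} (ii).

In the remaining case, let $C$ be the intersection of $Z$ with $k-1$
general members of $|lA|$, where $lA$ is very ample. Then $C$ is an
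irreducible curve, and its image in $T$ is a curve different from
$\Gamma_T$. Hence $\xi\cdot C>0$. It follows that the integer
$\xi\cdot A^{k-1}\cdot Z$ is positive. Since $A$ and $\xi$ are nef, we
obtain
$$
\deg_LZ\geq N\,\xi\cdot A^{k-1}\cdot Z\geq N.
$$
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorems \ref{reider} and \ref{extremal}]
We apply Theorem \ref{main} with $r=1$. The case $d=n$ is Theorem
\ref{extremal}. If $n\geq3$ and $d=n-1$, then $Y$ is neither a curve nor
$X$. So $M=(n-1)L$ satisfies the conditions of Theorem \ref{reider}.
\end{proof}

\begin{rem}
In Theorem \ref{reider}, we may instead arrange that $K_X$ is ample and
that the base locus contains a subvariety of codimension two. Take $Y$ and
$H$ from Theorem \ref{hyper} with $d=2$ and $r=1$. Let $T$ be a smooth
projective variety of dimension $n-2$ with $K_T$ ample. Put $X=Y\times T$
and $M=2H+NK_T$. A curve either lies in a fiber $Y\times\{t\}$ or has
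positive degree with respect to $K_T$. In both cases $M\cdot C\geq N$.
We also have $M^n\geq N$, and the base locus of $|K_X+M|$ contains
$\Xi\times T$.
\end{rem}

\section{Optimal constants}\label{sec6}

\begin{proof}[Proof of Theorem \ref{optimal}]
We put $r=1$ for freeness and $r=2$ for separation of points. We have to
show that (a) holds if and only if $c>rd^d$.

Assume that $c>rd^d$. Choose a real number $c_d$ with
$r^{1/d}d<c_d<c^{1/d}$. For $k\neq d$, choose $c_k$ so large that
$\sum_{k=1}^nr^{1/k}k/c_k\leq1$. Let $N$ be an integer greater than all the
numbers $c_k^k$. Then Theorem \ref{ask} gives (a).

Assume that $c\leq rd^d$, and let $N$ be any integer. We apply Theorem
\ref{main} with $\max\{N,c\}$ in place of $N$ and with $\Xi$ reduced.
We put $M=dL$. Then $\deg_MY=rd^d\geq c$, and every other subvariety has
degree at least $\max\{N,c\}$. So $M$ satisfies the numerical conditions
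in (a). However, $|K_X+M|$ has a base point if $r=1$, and it does not
separate the two points of $\Xi$ if $r=2$. Thus (a) fails.
\end{proof}

\end{document}
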